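\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{sqmainthm}{Main Theorem for Squares}

\def\G{{\mathcal{G}}}
\def\HH{{\mathcal{H}}}
\def\E{{\mathbb{E}}}
\def\chil{\chi_{\ell}}

\title{Shannon's Bound for Painting Hypergraphs and Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alon and Kim conjectured that the edges of every $r$-uniform hypergraph with
maximum degree $D$, repeated edges allowed, can be properly colored with
$(r-1+\frac1r+o(1))D$ colors. We prove this, even for online list coloring. It
follows that if the vertices of degree more than $r$ in a graph $G$ are pairwise
nonadjacent, then $G^2$ has paint number at most $(r-1+\frac1r+o(1))\Delta$.
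Both bounds are asymptotically sharp whenever a projective plane of order $r-1$
exists.
\end{abstract}

\section{Introduction}

Greedy coloring shows that a graph with maximum degree $\Delta$ has chromatic
number $\chi\le\Delta+1$, and much work has gone into lowering this bound when
the clique number $\omega$ is smaller. Brooks~\cite{Brooks} saved one color, and
Borodin and Kostochka~\cite{BK} conjectured when a second can be saved.
Reed~\cite{Reed} conjectured that $\chi\le\lceil(\Delta+1+\omega)/2\rceil$ for
every graph.

For the square $G^2$ the greedy bound is $\Delta^2+1$. Cranston and
Rabern~\cite{CR} lowered it to $\Delta^2-1$ for every connected graph with
$\Delta\ge3$ other than a Moore graph. They did so for the \emph{paint number}
$\chi_p$, the online version of the list chromatic number $\chil$. Their paper
points to two wider questions. One is whether bounds of this kind survive in the
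online setting. The other is whether the squares that are hardest to color are
no harder than their cliques force them to be.

\begin{conj}[Wegner~\cite{Wegner}]
\label{wegner}
Among graphs $G$ with maximum degree at most $\Delta$, the largest value of
$\chi(G^2)$ equals the largest value of $\omega(G^2)$.
\end{conj}

We study both questions for unbalanced graphs. Fix $r\ge2$, and let
$\G_{\Delta,r}$ be the class of graphs with maximum degree at most $\Delta$ in
which the vertices of degree more than $r$ are pairwise nonadjacent. Greedy
coloring of their squares uses about $r\Delta$ colors. The largest cliques are
smaller by a constant factor, and the role of the Moore graphs is now played by
projective planes. Let
\[
\kappa_r=r-1+\frac1r .
\]
Take a projective plane of order $r-1$ (a triangle when $r=2$). Replace each of
its $r^2-r+1$ lines by $\lfloor\Delta/r\rfloor$ vertices, each adjacent to the
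$r$ points of that line. The resulting graph is in $\G_{\Delta,r}$, and the new
vertices form a clique of size at least $\kappa_r\Delta-r^2$ in its square.

In this example, coloring the new vertices means coloring the edges of a
hypergraph with repeated edges. So we meet a well-known problem. A hypergraph is
\emph{$t$-simple} if every two of its edges share at most $t$ vertices.

\begin{conj}[Alon--Kim~\cite{AK}]
\label{AKconj}
Fix $r\ge t\ge1$. Every $r$-uniform $t$-simple hypergraph with maximum degree at
most $D$ has chromatic index at most $(t-1+\frac1t+o(1))D$, as $D\to\infty$.
\end{conj}

The case $t=1$ follows from the theorem of Pippenger and Spencer~\cite{PS},
which Kahn~\cite{Kahn} extended to list coloring. At the other end, the case
$t=r$ puts no restriction on the hypergraph. When $r=2$ it follows from
Shannon's bound $3D/2$ for multigraphs~\cite{Shannon}, whose list version is due
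to Borodin, Kostochka, and Woodall~\cite{BKW}. For larger $r$,
F\"uredi~\cite{Furedi} proved that at most $\kappa_rD$ edges can be pairwise
intersecting. F\"uredi, Kahn, and Seymour~\cite{FKS} proved that the fractional
chromatic index is at most $\kappa_rD$.

As far as we know, the case $t=r$ was open for every $r\ge3$, even for ordinary
coloring. When $r=3$, the greedy bound is $3D$ and the conjectured bound is
about $\frac73D$. Combining F\"uredi's theorem with the bound of Hurley, de
Joannis de Verclos, and Kang~\cite{HJK} toward Reed's conjecture gives about
$2.92D$. Even the full strength of Reed's conjecture would give only $\frac83D$
in this way.

We prove the case $t=r$ of Conjecture~\ref{AKconj} for all $r$, and we prove it
for online list coloring. Below, $L(\HH)$ denotes the line graph of $\HH$. Since
$\chi\le\chil\le\chi_p$, the same bound holds for the chromatic index and the
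list chromatic index.

\begin{mainthm}
For each $r\ge2$ there is a constant $C_r$ with the following property. If $\HH$
is a hypergraph, possibly with repeated edges, in which each edge has at most
$r$ vertices and each vertex lies in at most $D$ edges, where $D\ge2$, then
\[
\chi_p(L(\HH))\le\Bigl(r-1+\frac1r\Bigr)D+C_rD^{2/3}(\ln D)^{1/3}.
\]
\end{mainthm}

We deduce the same bound for $\chi_p(G^2)$, with $\Delta$ in place of $D$, for
every $G\in\G_{\Delta,r}$. So whenever a projective plane of order $r-1$ exists,
the analogue of Conjecture~\ref{wegner} for $\G_{\Delta,r}$ holds
asymptotically, even with $\chi_p$ in place of $\chi$. We do not settle
Conjecture~\ref{wegner} itself, or the cases $1<t<r$ of Conjecture~\ref{AKconj}.

The proof has two parts. The first is a strategy for Painter, for graphs with
few maximal cliques. It needs roughly $(d(v)+b(v))/2$ colors at each vertex $v$,
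where $b$ is any function whose reciprocals sum to at most 1 on every clique.
Taking $b=\omega$ gives Reed's bound, but we gain more by making $b(v)$ large
where $d(v)$ is small. The second part is an inequality for intersecting
families. It shows that in the line graph of a hypergraph, the vertices of a
large clique have small enough degrees for this gain to reach $\kappa_rD$.

Several ingredients have earlier sources. Resampling a random maximum
independent set on a closed neighborhood is the key step in the proof of the
fractional version of Reed's conjecture; see~\cite[Chapter~21]{MR}. Reciprocal
weights like ours were used for online matching by Cohen and Wajc~\cite{CW}.
Bernshteyn~\cite{Bernshteyn} applied the local lemma to a uniformly random
partial coloring. Probabilistic proofs of that type do not transfer directly to
the online game, as Kierstead and Rabern~\cite{KR} remark about Johansson's
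theorem. We get around this by having Painter maintain Shearer's
condition~\cite{Shearer} from round to round.

Section~\ref{prelims} contains definitions and two general lemmas. In
Section~\ref{mainproof} we state the two parts just described and derive the
Main Theorem from them. We prove them in Section~\ref{lemmas}.
Section~\ref{squares} treats squares.

\section{Preliminaries}
\label{prelims}

All graphs and hypergraphs are finite, and edges of hypergraphs are nonempty.
Repeated edges are counted with multiplicity. A hypergraph has \emph{rank at
most $r$} if each edge has at most $r$ vertices. Its \emph{line graph} has a
vertex for each edge, with two adjacent when the edges intersect. For a vertex
$v$ of a graph, $d(v)$ is its degree and $N[v]$ is its closed neighborhood. For
a set $Q$ of vertices, $N[Q]=\bigcup_{v\in Q}N[v]$.

The painting game is due to Schauz~\cite{Schauz} and Zhu~\cite{Zhu}. It is
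played on a graph $G$ with a function $f:V(G)\to\mathbb Z^+$. In each round
Lister presents a nonempty set $S$ of unpainted vertices, and Painter paints an
independent subset of $S$. Each vertex of $S$ that stays unpainted suffers a
\emph{loss}. The graph is \emph{$f$-paintable} if Painter can ensure that every
vertex $v$ suffers fewer than $f(v)$ losses. The paint number $\chi_p(G)$ is the
least constant $f$ for which he can do so.

The only outside result that we need is the set-pair inequality.

\begin{thmA}[Bollob\'as~\cite{Bollobas}]
Let $A_1,\dots,A_m$ and $B_1,\dots,B_m$ be sets of size at most $r$. If
$A_i\cap B_j=\emptyset$ exactly when $i=j$, then $m\le\binom{2r}{r}$.
\end{thmA}

\begin{lemma}
\label{fewcliques}
If $\HH$ has rank at most $r$ and maximum degree at most $D$, then each vertex
of $L(\HH)$ lies in at most $(rD+1)^{\binom{2r}{r}}$ maximal cliques.
\end{lemma}

\begin{proof}
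Let $Q$ be a maximal clique containing the edge $e$. By maximality, every edge
that meets all members of $Q$ lies in $Q$. Choose a minimal subfamily
$\{A_1,\dots,A_m\}$ of $Q$ such that every edge meeting all of $A_1,\dots,A_m$
lies in $Q$. For each $i$, minimality gives an edge $B_i$ that misses $A_i$ and
meets every other $A_j$. So $m\le\binom{2r}{r}$ by Theorem~A. The clique $Q$
consists of exactly the edges that meet every $A_i$, so it is determined by
$A_1,\dots,A_m$. Each $A_i$ is one of the at most $rD$ edges that meet $e$.
\end{proof}

Next we give a form of the local lemma that Painter can use in every round. Let
$K$ be a graph, and let $p=(p_x)_{x\in V(K)}$ be a vector of nonnegative reals.
For $U\subseteq V(K)$, let
\[
Z_U(p)=\sum_{T}\ \prod_{x\in T}(-p_x),
\]
where $T$ runs over the independent subsets of $U$. Thus $Z_\emptyset=1$, and
for each $x\in U$,
\begin{equation}
\label{recursion}
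Z_U=Z_{U-x}-p_xZ_{U\setminus N[x]}.
\end{equation}
The vector $p$ is \emph{safe on $U$} if $Z_W(p)>0$ for all $W\subseteq U$. It is
\emph{safe} if it is safe on $V(K)$. This is Shearer's condition. Parts (a) and
(b) below are standard, and the claim inside the proof is the usual induction
for Shearer's lemma; see~\cite{SS,HV}. Part (c) is what makes the condition
useful in a game.

\begin{lemma}
\label{local}
Let $K$ be a graph.
\begin{enumerate}
\item[(a)] Let $h\ge2$. If $|N[x]|\le h$ and $p_x\le\frac1{3h}$ for all $x$,
then $p$ is safe.
\item[(b)] If $p$ is safe, then $p_x<1$ for all $x$.
\item[(c)] Let $p$ be safe, and let $p'$ be a random nonnegative vector that
takes finitely many values. If
\[
\E\bigl[\,p'_x\bigm|(p'_y)_{y\notin N[x]}\,\bigr]\le p_x
\]
for all $x$, then $p'$ is safe with positive probability.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we show by induction on $|U|$ that $Z_U\ge(1-\frac1h)Z_{U-x}>0$ for all
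$x\in U$. Deleting the neighbors of $x$ from $U-x$ one at a time gives
\[
Z_{U\setminus N[x]}\le\bigl(1-\tfrac1h\bigr)^{-(h-1)}Z_{U-x}\le3Z_{U-x},
\]
and \eqref{recursion} completes the step. Part (b) holds since
$Z_{\{x\}}=1-p_x$. For (c) we use the following claim twice.

\smallskip
\noindent\textbf{Claim.} \emph{Let $p$ be safe on $U$. Let $F$ be a real
function on the subsets of $U$ such that $F(\emptyset)=1$ and}
\[
F(W)\ge F(W-x)-p_xF(W\setminus N[x])\qquad\text{whenever }x\in W\subseteq U.
\]
\emph{Then $\varphi(W)=F(W)/Z_W(p)$ is nondecreasing under inclusion. In
particular, $\varphi\ge1$.}

\smallskip
We show by induction on $|W|$ that $\varphi(W)\ge\varphi(W-x)$. The induction
hypothesis gives $\varphi(W\setminus N[x])\le\varphi(W-x)$. Hence
\[
F(W)\ge\varphi(W-x)\bigl(Z_{W-x}-p_xZ_{W\setminus N[x]}\bigr)=\varphi(W-x)Z_W,
\]
which proves the claim.

Our first use of the claim is to show that every nonnegative vector $s$
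satisfies the following, for $x\in U$.
\begin{equation}
\label{extend}
\text{If $s$ is safe on $U-x$ and $Z_U(s)>0$, then $s$ is safe on $U$.}
\end{equation}
Fix $W$ with $x\in W\subseteq U$, and put $F(T)=Z_{T\cap W}(s)$ for
$T\subseteq U-x$. This function is positive. It satisfies the hypothesis of the
claim for $s$ on $U-x$: use \eqref{recursion} when the deleted vertex is in $W$,
and positivity when it is not. So $\varphi(U\setminus N[x])\le\varphi(U-x)$, and
\[
Z_W(s)=F(U-x)-s_xF(U\setminus N[x])\ge\varphi(U-x)Z_U(s)>0.
\]
This proves \eqref{extend}.

Now let $Z^+_U$ equal $Z_U(p')$ if $p'$ is safe on $U$, and 0 otherwise. For
each $x\in U$,
\[
Z^+_U\ge Z^+_{U-x}-p'_xZ^+_{U\setminus N[x]}.
\]
Indeed, if $p'$ is not safe on $U-x$, then the right side is at most 0.
Otherwise the right side equals $Z_U(p')$, and when this is positive we have
equality by \eqref{extend}. The variable $Z^+_{U\setminus N[x]}$ is nonnegative
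and is determined by $(p'_y)_{y\notin N[x]}$. Taking expectations, we see that
$F(U)=\E Z^+_U$ satisfies the hypothesis of the claim for $p$. Thus
$\E Z^+_{V(K)}\ge Z_{V(K)}(p)>0$, which proves (c).
\end{proof}

\section{Proof of Main Theorem}
\label{mainproof}

Here we derive the Main Theorem from two lemmas, whose proofs appear in
Section~\ref{lemmas}. The first is the criterion for paintability.

\begin{lemma}
\label{criterion}
Let $G$ be a graph with maximum degree at most $\Delta$, where $\Delta\ge1$.
Suppose that each neighborhood is a union of at most $r$ cliques, and that each
vertex lies in at most $M$ maximal cliques. Let $b:V(G)\to(0,\infty)$ satisfy
\begin{equation}
\label{harmonic}
\sum_{v\in Q}\frac1{b(v)}\le1\qquad\text{for every clique }Q.
\end{equation}
Fix $\eta\in(0,\frac14]$, and let $h=(\Delta+1)^3M$ and $g=1+2\eta^{-2}\ln(3h)$.
Then $G$ is $f$-paintable whenever every vertex $v$ satisfies
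\[
f(v)>\frac12\Bigl(d(v)+\frac{b(v)}{1-2\eta}\Bigr)+rg.
\]
\end{lemma}

The second lemma will verify \eqref{harmonic}. It holds with equality for a
projective plane of order $r-1$ in which each line is repeated $D/r$ times.

\begin{lemma}
\label{intersecting}
Let $r\ge2$. Let $Q$ be a hypergraph of rank at most $r$ and maximum degree at
most $D$ in which every two edges intersect. Then
\[
\sum_{e\in Q}\frac{1}{\bigl(r-2+\frac2r\bigr)D+\sum_{e'\in Q}\bigl(|e\cap e'|-1\bigr)}\le1,
\]
where the inner sum includes $e'=e$.
\end{lemma}

\begin{proof}[Proof of the Main Theorem]
Let $G=L(\HH)$. Its maximum degree is less than $rD$, so $\chi_p(G)\le rD$ by
greedy painting. By choosing $C_r$ large, we may therefore assume that
$\eta=(\ln D/D)^{1/3}$ is at most $\frac14$.

Each neighborhood in $G$ is a union of at most $r$ cliques, one for each vertex
of the corresponding edge. By Lemma~\ref{fewcliques}, we can take $\Delta=rD$
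and $M=(rD+1)^{\binom{2r}{r}}$ in Lemma~\ref{criterion}. With these choices,
$g=O_r(D^{2/3}(\ln D)^{1/3})$.

For each edge $e$ of $\HH$, let
\[
b(e)=2\kappa_rD-d(e),
\]
where $d(e)$ is the degree of $e$ in $G$. Let $Q$ be a clique of $G$ containing
$e$. The degrees in $\HH$ of the vertices of $e$ sum to at most $rD$, and this
sum counts each edge $e'$ exactly $|e\cap e'|$ times. Hence
\[
d(e)\le rD-\sum_{e'\in Q}\bigl(|e\cap e'|-1\bigr).
\]
Since $2\kappa_r-r=r-2+\frac2r$, it follows that
\[
b(e)\ge\Bigl(r-2+\frac2r\Bigr)D+\sum_{e'\in Q}\bigl(|e\cap e'|-1\bigr)>0.
\]
So Lemma~\ref{intersecting} gives \eqref{harmonic}. Finally, $b(e)\le2rD$, so
\[
\frac12\Bigl(d(e)+\frac{b(e)}{1-2\eta}\Bigr)
=\kappa_rD+\frac{\eta\,b(e)}{1-2\eta}\le\kappa_rD+4r\eta D.
\]
By Lemma~\ref{criterion}, $\chi_p(G)\le\kappa_rD+4r\eta D+rg+1$. This is the
required bound.
\end{proof}

\section{Proofs of the two lemmas}
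\label{lemmas}

\subsection{Painter's strategy}

Suppose that Painter paints a maximum independent subset of the presented set. A
vertex that loses then has either one or at least two of its neighbors painted.
Losses of the second kind happen at most $d(v)/2$ times. A loss of the first
kind can happen only when $v$ competes with a clique, and in that case we give
$v$ a chance to win that grows with each such loss. Lemma~\ref{local} lets
Painter turn these chances into a deterministic strategy.

\begin{proof}[Proof of Lemma~\ref{criterion}]
Let $\beta(v)=b(v)/(1-2\eta)$. Painter keeps a counter $a(v)$ for each vertex,
initially 0. A vertex becomes \emph{urgent} as soon as $\beta(v)-a(v)\le g$.
From then on its counter never changes, and we call it urgent even after it is
painted. A vertex is \emph{active} if it is neither painted nor urgent. The
\emph{weight} of $v$ is
\[
w(v)=\begin{cases}
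1/(\beta(v)-a(v))&\text{if $v$ is active or urgent,}\\
0&\text{otherwise.}
\end{cases}
\]
So active vertices have weight less than $1/g$, and urgent vertices have weight
at least $1/g$. For a set $A$ of vertices, $w(A)$ is its total weight.

\medskip
\noindent\textbf{The invariant.}
Form a graph $K$ on the maximal cliques of $G$, in which distinct $Q$ and $Q'$
are adjacent if $N[Q]\cap N[Q']\ne\emptyset$. At most
$(\Delta+1)(\Delta^2+1)$ vertices are within distance 2 of a given clique. So
each closed neighborhood in $K$ has size at most $h$. Let
\[
\lambda=\frac{\eta(g-1)}2=\frac{\ln(3h)}{\eta}
\qquad\text{and}\qquad
p_Q=\frac1{3h}\exp\bigl(\lambda(w(Q)-1+2\eta)\bigr).
\]
Painter will keep the vector $p$ safe. Initially $w(Q)\le1-2\eta$ by
\eqref{harmonic}, so $p$ is safe by Lemma~\ref{local}(a). As long as $p$ is
safe, Lemma~\ref{local}(b) gives
\begin{equation}
\label{load}
w(Q)\le1-\eta\qquad\text{for every clique }Q.
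\end{equation}

\medskip
\noindent\textbf{One round.}
Suppose that $p$ is safe and Lister presents $S$. Let $J$ be a maximal
independent subset of the urgent vertices of $S$. Let $T$ be the set of active
vertices of $S$ with no neighbor in $J$. Painter will paint $J\cup I$, where $I$
is a maximum independent set of $G[T]$. Every vertex of $T\setminus I$ has a
neighbor in $I$. If it has exactly one, then we call its loss \emph{narrow} and
increase its counter by 1. No other counter changes.

To find a suitable $I$, choose it at random among the maximum independent sets
of $G[T]$, with probability proportional to $\prod_{v\in I}w(v)$. Let $w'$ and
$p'$ be the resulting values of $w$ and $p$. For each vertex $v$, let
\[
X_v=\max\{w'(v)-w(v),0\}\qquad\text{and}\qquad Y_v=\max\{w(v)-w'(v),0\}.
\]
Thus $X_v=w(v)^2/(1-w(v))$ if $v$ has a narrow loss, and $Y_v=w(v)$ if
$v\in I$. In all other cases these variables are 0. Both are determined by
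$I\cap N[v]$. We show that
\begin{equation}
\label{drift}
\E\bigl[X_v\bigm|I\setminus N[v]\bigr]\le(1-\eta)\,\E\bigl[Y_v\bigm|I\setminus N[v]\bigr].
\end{equation}

This is trivial if $v\notin T$, so let $v\in T$ and fix $I\setminus N[v]$. Let
$A$ be the set of vertices of $T\cap N[v]$ with no neighbor in
$I\setminus N[v]$, and note that $v\in A$. The set $I\cap N[v]$ is now a random
maximum independent set of $G[A]$, again with probability proportional to the
product of its weights.

If $A$ is not a clique, then $I\cap N[v]$ has at least two vertices. It does not
contain $v$, since $v$ is adjacent to the rest of $A$. So $X_v=Y_v=0$.

If $A$ is a clique, then $I\cap N[v]$ is a single vertex. By \eqref{load}, this
vertex is $v$ with probability
\[
\pi=\frac{w(v)}{w(A)}\ge\frac{w(v)}{1-\eta}.
\]
The conditional expectation of $X_v$ is $(1-\pi)w(v)^2/(1-w(v))\le w(v)^2$. That
of $Y_v$ is $\pi w(v)\ge w(v)^2/(1-\eta)$. This proves \eqref{drift}.

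Now fix a maximal clique $Q$, and let $X=\sum_{v\in Q}X_v$ and
$Y=\sum_{v\in Q}Y_v$. Write $\E_Q$ for expectation conditioned on
$I\setminus N[Q]$. For each $v\in Q$, this set is determined by
$I\setminus N[v]$. So \eqref{drift} gives
\[
\E_QX\le(1-\eta)\,\E_QY.
\]
Active vertices have weight less than $1/g$, so $X\le w(Q)/(g-1)\le1/(g-1)$. At
most one vertex of $Q$ lies in $I$, so $Y\le1/g$. Hence $z=\lambda(X-Y)$
satisfies $|z|\le\eta/2$, and
\[
\exp(z)\le1+z+z^2\le1+\lambda(X-Y)+\frac\eta2\lambda(X+Y).
\]
It follows that
\[
\E_Q\exp(z)\le1+\lambda\Bigl(\bigl(1+\tfrac\eta2\bigr)(1-\eta)-\bigl(1-\tfrac\eta2\bigr)\Bigr)\E_QY\le1.
\]
Since $p'_Q=p_Q\exp(z)$, we have $\E_Qp'_Q\le p_Q$.

If $Q'$ is neither equal nor adjacent to $Q$ in $K$, then $p'_{Q'}$ is
determined by $I\cap N[Q']$, and hence by $I\setminus N[Q]$. So
Lemma~\ref{local}(c) applies, and some choice of $I$ makes $p'$ safe. Painter
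makes such a choice.

\medskip
\noindent\textbf{Counting losses.}
Inequality \eqref{load} now holds throughout the game. Urgent vertices keep
their weight, so each clique contains at most $g$ vertices that ever become
urgent. Thus each vertex $v$ has at most $rg$ neighbors that ever become urgent.

Consider a loss of $v$. If $v$ is urgent at the start of the round, or is active
but not in $T$, then it has a neighbor in $J$. Each vertex is painted only once,
so this happens at most $rg$ times. Otherwise either the loss is narrow or $v$
has at least two neighbors in $I$. Suppose there are $a$ losses of the first of
these kinds and $m$ of the second. Then $a+2m\le d(v)$. Also $a\le\beta(v)$,
since the counter increases only while $\beta(v)-a(v)>g>1$. So the number of
losses of $v$ is at most
\[
rg+a+m\le rg+\frac{d(v)+\beta(v)}2<f(v).\qedhere
\]
\end{proof}

\subsection{The inequality for intersecting families}

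The inner sum in Lemma~\ref{intersecting} measures how often other edges meet
$e$ in more than one vertex. We bound it from below, on average, by a second
moment count over pairs of vertices. An average alone would not suffice, since
the lemma concerns a sum of reciprocals, but the same count also controls the
variance.

\begin{proof}[Proof of Lemma~\ref{intersecting}]
First let $r=2$. If all edges share a vertex, then $|Q|\le D$ and each
denominator is at least $D$. Otherwise $Q$ is a triangle with edge
multiplicities $m_1,m_2,m_3$, where $m_1+m_2+m_3\le3D/2$. The sum is then
$\sum_i m_i/(D+m_i)$, which is at most 1 by concavity.

From now on let $r\ge3$, and assume that $Q$ has an edge. Write
$\kappa=\kappa_r$ and $c=r-2+\frac2r$, so that
\[
c+r=2\kappa\qquad\text{and}\qquad\kappa-c=1-\frac1r.
\]
Let $q=|Q|/D$. For distinct vertices $u$ and $v$, let $x_vD$ be the number of
edges containing $v$, and let $x_{uv}D$ be the number containing both. Thus
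$0\le x_v\le1$. For each edge $e$, let
\[
\sigma(e)=\sum_{v\in e}x_v=\frac1D\sum_{e'\in Q}|e\cap e'|.
\]
Then $q\le\sigma(e)\le r$. Choose $e$ uniformly from $Q$, and let $\bar\sigma$
and $V$ be the mean and variance of $\sigma=\sigma(e)$. We must show that
\begin{equation}
\label{goal}
\E\,\frac{q}{c+\sigma-q}\le1.
\end{equation}
This is clear if $q\le c$, so we assume that $q>c$.

\medskip
\noindent\textbf{Step 1: a second moment count.}
Note that $\sum_vx_v^2=q\bar\sigma$. Summing over ordered pairs of distinct
vertices, we have
\begin{align*}
\sum_{u\ne v}x_{uv}^2
&=\frac1{D^2}\sum_{e,e'}|e\cap e'|\bigl(|e\cap e'|-1\bigr)\le rq(\bar\sigma-q),\\
\sum_{u\ne v}x_{uv}x_ux_v
&=\frac1D\sum_e\Bigl(\sigma(e)^2-\sum_{v\in e}x_v^2\Bigr)=q(\bar\sigma^2+V)-\sum_vx_v^3,\\
\sum_{u\ne v}x_u^2x_v^2&=q^2\bar\sigma^2-\sum_vx_v^4.
\end{align*}
The first line uses $1\le|e\cap e'|\le r$. Since $2rx^3-x^4\le(2r-1)x^2$ for
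$x\in[0,1]$, we get
\[
0\le\sum_{u\ne v}(rx_{uv}-x_ux_v)^2
\le r^3q(\bar\sigma-q)-2rq(\bar\sigma^2+V)+q^2\bar\sigma^2+(2r-1)q\bar\sigma.
\]
Dividing by $q$ gives
\begin{equation}
\label{moment}
\Phi(\bar\sigma)\ge2rV,\qquad\text{where}\quad
\Phi(s)=r^3(s-q)-(2r-q)s^2+(2r-1)s.
\end{equation}

This already implies F\"uredi's bound $q\le\kappa$. Suppose instead that
$q>\kappa$. For $0\le s\le r$ we then have
$\Phi'(s)\ge r^3+2r-1-2r(2r-\kappa)=r^3-2r^2+1>0$. So
$\Phi(\bar\sigma)\le\Phi(r)=r^2(r-1)(\kappa-q)<0$, contradicting \eqref{moment}.

\medskip
\noindent\textbf{Step 2: a change of variables.}
Let
\[
\delta=\kappa-q,\qquad\theta=q-c,\qquad y=\sigma-(r-2\delta),\qquad\bar y=\E y.
\]
Then $\delta\ge0$, $\theta>0$, and $\delta+\theta=1-\frac1r$. Also
$c+\sigma-q=q+y$ and $-\theta\le y\le2\delta$. Expanding $\Phi$ about
$r-2\delta$ gives
\[
\Phi(\bar\sigma)=-\delta A+B\bar y-(2r-q)\bar y^2,
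\]
where
\begin{align*}
A&=r^3-3r^2+2+\Bigl(4-\frac4r\Bigr)\delta+4\delta^2,\\
B&=r^3-2r^2+1+\Bigl(2r+4-\frac4r\Bigr)\delta+4\delta^2.
\end{align*}
Both $A$ and $B$ are positive, since $r\ge3$. So \eqref{moment} implies that
$\bar y\ge0$. Since $V=\E y^2-\bar y^2$, it also implies that
\begin{equation}
\label{moment2}
B\bar y\ge\delta A+2r\,\E y^2-q\bar y^2.
\end{equation}

\medskip
\noindent\textbf{Step 3: the contradiction.}
Suppose that \eqref{goal} fails. Since $q+y\ge c$, we have
\[
\frac q{q+y}=1-\frac yq+\frac{y^2}{q(q+y)}\le1-\frac yq+\frac{y^2}{qc}.
\]
Taking expectations gives
\begin{equation}
\label{fail}
\E y^2>c\bar y.
\end{equation}
On the other hand, $(2\delta-y)(y+\theta)\ge0$, so
$\E y^2\le(2\delta-\theta)\bar y+2\delta\theta$. Together with \eqref{fail},
this gives $(q-2\delta)\bar y<2\delta\theta$. Here
$q-2\delta=\frac{(r-2)^2}r+3\theta>0$. Thus $\delta>0$, and
$\rho=\bar y/\delta$ satisfies
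\begin{equation}
\label{rho}
0\le\rho<\frac{2\theta}{(r-2)^2/r+3\theta}.
\end{equation}
Substituting \eqref{fail} into \eqref{moment2} and dividing by $\delta$ gives
$A<R$, where
\[
R=\rho\,(B-2rc+q\rho\delta)
=\rho\Bigl((r-3)(r^2-r+1)+\Bigl(2r+4-\frac4r+q\rho\Bigr)\delta+4\delta^2\Bigr).
\]
We finish by showing that in fact $A>R$.

\smallskip
\noindent\emph{Case 1: $r=3$.}
Now $\theta\le\frac23$ and $q\le\frac73$, so \eqref{rho} gives $\rho<\frac47$
and $q\rho<\frac43$. Hence $R\le\frac47(10\delta+4\delta^2)$, while
$A=2+\frac83\delta+4\delta^2$. So
\[
21(A-R)\ge42-64\delta+36\delta^2>0,
\]
since this quadratic has negative discriminant.

\smallskip
\noindent\emph{Case 2: $r\ge4$.}
Now $(r-2)^2/r\ge1$ and $\theta<1$, so \eqref{rho} gives $\rho<\frac12$. Using
$q<r$ and $\delta<1$, we get $2R\le r^3-4r^2+\frac{13}2r+1+4\delta^2$. Also
$A\ge r^3-3r^2+2+4\delta^2$. So
\[
2(A-R)\ge r\Bigl(r^2-2r-\frac{13}2\Bigr)+3>0.\qedhere
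\]
\end{proof}

\section{Generalizing to squares}
\label{squares}

We return to the class $\G_{\Delta,r}$. Its members include the incidence graphs
of the hypergraphs in the Main Theorem, taking $D=\Delta\ge r$. They may also
have edges between vertices of small degree, and in the square we must paint the
vertices of large degree as well. Neither change affects the bound by more than
a constant.

\begin{sqmainthm}
Fix $r\ge2$. For $\Delta\ge2$, every graph $G\in\G_{\Delta,r}$ satisfies
\[
\chi_p(G^2)\le\Bigl(r-1+\frac1r\Bigr)\Delta+O_r\bigl(\Delta^{2/3}(\ln\Delta)^{1/3}\bigr).
\]
If a projective plane of order $r-1$ exists, then the maxima over
$G\in\G_{\Delta,r}$ of $\omega(G^2)$, $\chi(G^2)$, $\chil(G^2)$, and
$\chi_p(G^2)$ are all $(r-1+\frac1r+o(1))\Delta$.
\end{sqmainthm}

\begin{proof}
The second statement follows from the first, together with the construction in
the introduction.

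To prove the first, we partition $V(G)$ into three sets. Let $V_1$ consist of
the vertices of degree more than $r$. Let $V_2$ consist of the remaining
vertices that have at least one neighbor and have all their neighbors in $V_1$.
Let $V_3$ be the rest.

No two vertices of $V_2$ are adjacent in $G$. So $G^2[V_2]$ is the line graph of
the hypergraph with one edge $N_G(v)$ for each $v\in V_2$. This hypergraph has
rank at most $r$ and maximum degree at most $\Delta$. By the Main Theorem,
$G^2[V_2]$ is $k$-paintable for
\[
k=\bigl\lceil\kappa_r\Delta+C_r\Delta^{2/3}(\ln\Delta)^{1/3}\bigr\rceil>(r-1)\Delta.
\]
We show that $G^2$ is $(k+r)$-paintable.

When Lister presents $S$, Painter first paints a maximal subset $J$ of
$S\cap V_1$ that is independent in $G^2$. He then plays one round of his
strategy for $G^2[V_2]$, taking as the presented set those vertices of
$S\cap V_2$ with no $G^2$-neighbor in $J$. Finally, he adds vertices of
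$S\cap V_3$ for as long as the painted set stays independent in $G^2$.

A vertex of $V_1$ loses only when a vertex of $V_1$ at distance 2 from it is
painted. Each of its neighbors in $G$ has degree at most $r$, so this happens at
most $(r-1)\Delta$ times.

For a vertex $v\in V_2$, the only vertices of $V_1$ within distance 2 are its
own neighbors, because $V_1$ is independent in $G$. So $v$ loses at most $r$
times because of $J$, and fewer than $k$ times in the game on $G^2[V_2]$.

A vertex of $V_3$ is either isolated or has a neighbor of degree at most $r$. So
its degree in $G^2$ is at most $(r-1)\Delta+r$, and this bounds its number of
losses.

In each case there are fewer than $k+r$ losses.
\end{proof}

Lemma~\ref{criterion} assumes that neighborhoods are covered by few cliques and
that maximal cliques are few. We used the first assumption to count urgent
neighbors, and the second to bound the degrees in $K$. We know of no example
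showing that either is needed, so we end with the following conjecture.

\begin{conj}
For each $\varepsilon>0$ there exists $\Delta_0$ such that the following holds
for all $\Delta\ge\Delta_0$. Let $G$ be a graph with maximum degree at most
$\Delta$, and let $b:V(G)\to(0,\infty)$ satisfy \eqref{harmonic}. Then $G$ is
$f$-paintable whenever $f(v)\ge\frac12(d(v)+b(v))+\varepsilon\Delta$ for all $v$.
\end{conj}

\begin{thebibliography}{99}

\bibitem{AK} N.~Alon and J.~H. Kim, On the degree, size, and chromatic index of
a uniform hypergraph, \emph{J. Combin. Theory Ser. A} 77 (1997), 165--170.

\bibitem{Bernshteyn} A.~Bernshteyn, The Johansson--Molloy theorem for
DP-coloring, \emph{Random Structures Algorithms} 54 (2019), 653--664.

\bibitem{Bollobas} B.~Bollob\'as, On generalized graphs, \emph{Acta Math. Acad.
Sci. Hungar.} 16 (1965), 447--452.

\bibitem{BK} O.~V. Borodin and A.~V. Kostochka, On an upper bound of a graph's
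chromatic number, depending on the graph's degree and density, \emph{J. Combin.
Theory Ser. B} 23 (1977), 247--250.

\bibitem{BKW} O.~V. Borodin, A.~V. Kostochka, and D.~R. Woodall, List edge and
list total colourings of multigraphs, \emph{J. Combin. Theory Ser. B} 71 (1997),
184--204.

\bibitem{Brooks} R.~L. Brooks, On colouring the nodes of a network, \emph{Proc.
Cambridge Philos. Soc.} 37 (1941), 194--197.

\bibitem{CW} I.~R. Cohen and D.~Wajc, Randomized online matching in regular
graphs, \emph{Proc. 29th ACM--SIAM Symposium on Discrete Algorithms} (2018).

\bibitem{CR} D.~W. Cranston and L.~Rabern, Painting squares in $\Delta^2-1$
shades, arXiv:1311.1251.

\bibitem{Furedi} Z.~F\"uredi, Maximum degree and fractional matchings in uniform
hypergraphs, \emph{Combinatorica} 1 (1981), 155--162.

\bibitem{FKS} Z.~F\"uredi, J.~Kahn, and P.~D. Seymour, On the fractional
matching polytope of a hypergraph, \emph{Combinatorica} 13 (1993), 167--180.

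\bibitem{HV} N.~J.~A. Harvey and J.~Vondr\'ak, Short proofs for generalizations
of the Lov\'asz Local Lemma: Shearer's condition and cluster expansion,
arXiv:1711.06797.

\bibitem{HJK} E.~Hurley, R.~de~Joannis de~Verclos, and R.~J. Kang, An improved
procedure for colouring graphs of bounded local density, \emph{Advances in
Combinatorics} 2022:7.

\bibitem{Kahn} J.~Kahn, Asymptotically good list-colorings, \emph{J. Combin.
Theory Ser. A} 73 (1996), 1--59.

\bibitem{KR} H.~Kierstead and L.~Rabern, Extracting list colorings from large
independent sets, arXiv:1512.08130.

\bibitem{MR} M.~Molloy and B.~Reed, \emph{Graph Colouring and the Probabilistic
Method}, Springer, 2002.

\bibitem{PS} N.~Pippenger and J.~Spencer, Asymptotic behavior of the chromatic
index for hypergraphs, \emph{J. Combin. Theory Ser. A} 51 (1989), 24--42.

\bibitem{Reed} B.~Reed, $\omega$, $\Delta$, and $\chi$, \emph{J. Graph Theory}
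27 (1998), 177--212.

\bibitem{Schauz} U.~Schauz, Mr.~Paint and Mrs.~Correct, \emph{Electron. J.
Combin.} 16 (2009), \#R77.

\bibitem{SS} A.~D. Scott and A.~D. Sokal, The repulsive lattice gas, the
independent-set polynomial, and the Lov\'asz local lemma, \emph{J. Stat. Phys.}
118 (2005), 1151--1261.

\bibitem{Shannon} C.~E. Shannon, A theorem on coloring the lines of a network,
\emph{J. Math. Physics} 28 (1949), 148--151.

\bibitem{Shearer} J.~B. Shearer, On a problem of Spencer, \emph{Combinatorica} 5
(1985), 241--245.

\bibitem{Wegner} G.~Wegner, Graphs with given diameter and a coloring problem,
Technical report, University of Dortmund, 1977.

\bibitem{Zhu} X.~Zhu, On-line list colouring of graphs, \emph{Electron. J.
Combin.} 16 (2009), \#R127.

\end{thebibliography}
\end{document}
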